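\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,dsfont}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ND}{N_{\rm D}}
\newcommand{\NN}{N_{\rm N}}
\newcommand{\one}{\mathds{1}}

\title{P\'olya's conjecture for convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove P\'olya's conjecture for the Dirichlet eigenvalues of all planar domains which are convex in one direction, and in particular of all convex planar domains. The proof reduces the problem to a one-dimensional one, for a density matrix carried by the slices of the domain. For arbitrary domains, the same reduction gives the conjectured bound up to a factor $1.103$ in the plane and $1.316$ in any dimension, where the Berezin--Li--Yau inequality loses factors $2$ and $\re$. In the Neumann case, we improve Kr\"oger's constant, and we prove the conjecture for all cylinders.
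\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Weyl's law states that the number of eigenvalues below $\Lambda$ of the Laplacian on a domain $\Omega\subset\R^d$ behaves, for large $\Lambda$, like
\[
 W_\Omega(\Lambda):=(2\pi)^{-d}\,|B_1|\,|\Omega|\,\Lambda^{d/2},
\]
where $B_1$ is the unit ball. P\'olya~\cite{P54} conjectured in 1954 that this asymptotic value is a bound at every energy, that is
\begin{equation}\label{eq:polya}
 \ND(\Lambda)\le W_\Omega(\Lambda)\le \NN(\Lambda)\qquad\text{for all }\Lambda>0,
\end{equation}
where $\ND$ and $\NN$ count the Dirichlet and Neumann eigenvalues. This was first proved for tiling domains~\cite{P61,Kellner}, and then for certain products~\cite{Laptev}. The disk, circular sectors and Dirichlet balls were settled by Filonov, Levitin, Polterovich and Sher~\cite{FLPS}, who later treated Dirichlet annuli~\cite{FLPS2}. Other special families can be found in~\cite{FS,HW,JL}. For an arbitrary domain, the best bounds of the same form that we know of are
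\begin{equation}\label{eq:BLYK}
 \ND(\Lambda)\le\Big(1+\frac2d\Big)^{d/2}W_\Omega(\Lambda)
 \quad\text{and}\quad
 \NN(\Lambda)\ge\frac{2}{d+2}\,W_\Omega(\Lambda).
\end{equation}
They are due to Berezin~\cite{Berezin} and Li--Yau~\cite{LY}, and to Kr\"oger~\cite{Kroger}, and both lose a factor $2$ in the plane. For convex domains, Frank and Larson~\cite{FL} proved the averaged form of~\eqref{eq:polya} for some Riesz exponents below $1$, and Filonov~\cite{Filonov} raised the planar Neumann factor from $0.5$ to about $0.627$.

In this work, we prove the Dirichlet conjecture for all convex planar domains, and we improve both constants in~\eqref{eq:BLYK}, for all domains and in all dimensions $d\ge2$.

\medskip

Our starting point is the dimension reduction introduced by Gontier, Lahbabi and Maichine~\cite{GLM} in Density Functional Theory. To a state $0\le\gamma\le1$ which commutes with the translations in a variable $x$, they associate the operator $G=(2\pi)^{-1}\int\gamma_k\rd k$, acting on the remaining variables $y$. This operator is free from the Pauli principle, and its trace is the number of particles per unit length. Conversely, the best state with a given $G=\sum_j g_j|\phi_j\rangle\langle\phi_j|$ is obtained by filling the orbitals $\re^{\ri kx}\phi_j(y)$ with $|k|\le\pi g_j$. For instance, the Fermi sea $\one(-\Delta\le1)$ corresponds to
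\begin{equation}\label{eq:sea}
 G=\frac1\pi\,(1+\Delta_y)_+^{1/2}.
\end{equation}

A general domain has no translation invariance. However, the filled orbitals can be described without diagonalizing $G$, as the solutions of
\[
 -\ri v'(x)=k\,G\,v(x),\qquad |k|\le\pi .
\]
This equation still makes sense when $G$ depends on $x$. On average over the boundary conditions, it has exactly $\int\Tr G(x)\rd x$ modes, even if the operators $G(x)$ do not commute. We apply this to the operator~\eqref{eq:sea} localized to the slices of $\Omega$, for which $\int\Tr G(x)\rd x$ is the Weyl term. The conjecture then follows from an inequality on each slice, which we prove when the slice is an interval.

Several ingredients are classical. Slicing with operator-valued coefficients goes back to Laptev and Weidl~\cite{LW}. For scalar $G$, the above equation is solved by the change of variables of March and Young~\cite{MY}. Counting eigenvalues with the phases of a unitary matrix is standard in oscillation theory~\cite[Chapter~10]{Atkinson}, and our inequality on an interval comes from a Kramers--Kronig relation.

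\medskip

Section~\ref{sec:main} contains the statements. The Dirichlet results are proved in Section~\ref{sec:D} and the Neumann ones in Section~\ref{sec:N}. In Appendix~\ref{sec:app}, we show why the argument needs connected slices to reach the sharp constant.

\section{Main results}\label{sec:main}

We write points of $\R^d$ as $(x,y)\in\R\times\R^{d-1}$, and we denote by $\Omega_x:=\{y:\ (x,y)\in\Omega\}$ the slices of $\Omega$. The semi-classical constants are
\[
 L_{\sigma,d}:=\frac1{(2\pi)^d}\int_{\R^d}(1-|p|^2)_+^\sigma\rd p
 =\frac{\Gamma(\sigma+1)}{(4\pi)^{d/2}\,\Gamma(\sigma+1+d/2)},
\]
so that $W_\Omega(\Lambda)=L_{0,d}|\Omega|\Lambda^{d/2}$. They satisfy $L_{0,1}=1/\pi$, $L_{1/2,1}=1/4$ and
\begin{equation}\label{eq:product}
 L_{\sigma,d}\,L_{\sigma+d/2,d'}=L_{\sigma,d+d'} .
\end{equation}
We also set
\begin{equation}\label{eq:cd}
 c_d:=\frac{L_{1,d-1}}{\pi L_{0,d}}=\frac{2}{\sqrt\pi}\,\frac{\Gamma(\frac{d+2}2)}{\Gamma(\frac{d+3}2)}
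 \quad\text{and}\quad
 C_d:=\frac{c_d}{2}\,\sqrt{d+1}\,\Big(1+\frac1d\Big)^{d/2}.
\end{equation}
Scalar products are linear in the second variable, and $g(D)$ is the Fourier multiplier with symbol $g$ in the variable $y$.

\subsection{Main results in the Dirichlet case}

Let $\Omega$ be an open set of finite measure, let $\lambda_1\le\lambda_2\le\cdots$ be its Dirichlet eigenvalues, and set $\ND(\Lambda):=\#\{k:\ \lambda_k<\Lambda\}$. We say that $\Omega\subset\R^2$ is \emph{convex in one direction} if, after a rotation, each slice $\Omega_x$ is an interval or is empty.

\begin{theorem}[P\'olya's conjecture]\label{th:convex}
Let $\Omega\subset\R^2$ be an open set of finite area which is convex in one direction. Then $\ND(\Lambda)\le W_\Omega(\Lambda)$ for all $\Lambda>0$. Equivalently,
\[
 \boxed{\ \lambda_k\ge\frac{4\pi k}{|\Omega|}\qquad\text{for all }k\ge1.\ }
\]
\end{theorem}

The proof is given in Section~\ref{ssec:interval}. The constant is optimal for every such domain, by Weyl's law. No regularity of the boundary is required.

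\begin{example}
The theorem applies to all convex polygons, and to any region of finite area between two continuous graphs. For the ellipse with semi-axes $a$ and $b$, it gives $\lambda_k\ge4k/(ab)$.
\end{example}

Without any geometric assumption, we obtain the conjecture up to a small factor (see Section~\ref{ssec:general} for the proof).

\begin{theorem}[Arbitrary domains]\label{th:general}
Let $d\ge2$ and let $\Omega\subset\R^d$ be an open set of finite measure. Then, for all $\Lambda>0$,
\[
 \ND(\Lambda)\le C_d\,W_\Omega(\Lambda).
\]
We have $C_2=2\sqrt3/\pi<1.103$, $C_3=2/\sqrt3<1.155$, and $C_d<\sqrt{2\re/\pi}<1.316$ for all $d$.
\end{theorem}

In the plane, this reads $\lambda_k\ge11.39\,k/|\Omega|$. The Li--Yau constant is $2\pi\approx6.28$, and the conjectured one is $4\pi\approx12.57$.

Both theorems come from the following reduction, which is proved in Section~\ref{ssec:reduction}. By scaling, it is enough to work at energy $\Lambda=1$.

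\begin{theorem}[Reduction to the slices]\label{th:reduction}
Let $d\ge2$, let $\Omega\subset\R^d$ be a bounded open set, and let $0\le g\in L^1(\R^{d-1})\cap L^\infty(\R^{d-1})$. Assume that, for all $x\in\R$ and all $\phi\in C_c^\infty(\Omega_x)$,
\begin{equation}\label{eq:slice}
 \int_{\Omega_x}\big(|\phi|^2-|\nabla\phi|^2\big)\le\pi^2\int_{\Omega_x}|g(D)\phi|^2 .
\end{equation}
Then
\[
 \ND(1)\le\rho_g\,|\Omega|,\qquad\text{where}\quad\rho_g:=\frac1{(2\pi)^{d-1}}\int_{\R^{d-1}}g(p)\rd p .
\]
\end{theorem}

Here, $g(D)$ plays the role of the reduced operator and $\rho_g$ is its density. The choice~\eqref{eq:sea} gives $\rho_g=L_{0,d}$. It would satisfy~\eqref{eq:slice} by Plancherel's theorem if the right-hand side were integrated over the whole space. The difficulty is that $g(D)$ is non-local, so that part of $g(D)\phi$ lies outside the slice. On an interval, this loss is compensated by the high frequencies of $\phi$.

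\begin{proposition}[An identity on intervals]\label{prop:interval}
For $p\in\R$, set $\nu(p):=(1-p^2)_+^{1/2}$ and $\tau(p):=\operatorname{sgn}(p)\,(p^2-1)_+^{1/2}$. For any bounded open interval $I$ and any $\phi\in C_c^\infty(I)$,
\[
 \int_I\big(|\phi|^2-|\phi'|^2\big)=\int_I|\nu(D)\phi|^2-\int_I|\tau(D)\phi|^2 .
\]
\end{proposition}

Together with Laptev's argument for products~\cite{Laptev}, Theorem~\ref{th:convex} also gives examples in higher dimensions (see Section~\ref{ssec:products}).

\begin{corollary}\label{cor:products}
Let $\Omega$ be as in Theorem~\ref{th:convex}, and let $\Omega'\subset\R^{d'}$ be any open set of finite measure. Then the Dirichlet conjecture holds for $\Omega\times\Omega'$.
\end{corollary}

\subsection{Main results in the Neumann case}

Let now $\Omega$ be a bounded Lipschitz domain, let $0=\mu_1\le\mu_2\le\cdots$ be its Neumann eigenvalues, and set $\NN(\Lambda):=\#\{k:\ \mu_k<\Lambda\}$. The next result is proved in Section~\ref{ssec:Nproof}.

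\begin{theorem}\label{th:neumann}
Let $d\ge2$ and let $\Omega\subset\R^d$ be a bounded Lipschitz domain. Then, for all $\Lambda>0$,
\begin{equation}\label{eq:Ncount}
 \NN(\Lambda)\ge c_d\,W_\Omega(\Lambda)
\end{equation}
and
\begin{equation}\label{eq:Nriesz}
 \sum_k(\Lambda-\mu_k)_+^{1/2}\ge L_{1/2,d}\,|\Omega|\,\Lambda^{(d+1)/2}.
\end{equation}
\end{theorem}

We have $c_2=8/(3\pi)>0.848$ and $c_3=3/4$, to be compared with $1/2$ and $2/5$ in~\eqref{eq:BLYK}. The constant in~\eqref{eq:Nriesz} is sharp, and Kr\"oger's inequality is the analogous bound with exponent $1$. The gain of $1/2$ in the exponent corresponds to one collapsed dimension, and has the following consequence.

\begin{corollary}[Cylinders]\label{cor:cylinder}
The Neumann conjecture holds for $\Omega\times(0,\ell)$, for every bounded Lipschitz domain $\Omega\subset\R^d$ with $d\ge2$, and every $\ell>0$.
\end{corollary}

For a general base, this was known for thin cylinders, under a regularity assumption on the boundary~\cite{HW}.

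\begin{remark}[What is not proved]
We do not obtain the sharp constant in~\eqref{eq:polya} for arbitrary domains, for convex bodies in dimension $d\ge3$, or for convex planar domains with Neumann conditions. By Theorem~\ref{th:reduction}, the Dirichlet conjecture for convex bodies would follow from~\eqref{eq:slice} with the operator~\eqref{eq:sea} on convex subsets of $\R^{d-1}$. We do not know whether this inequality holds.
\end{remark}

\section{Dirichlet eigenvalues}\label{sec:D}

\subsection{Counting the modes of a reduced operator}

We begin with the finite-dimensional version of the counting rule from the introduction.

\begin{lemma}\label{lem:count}
Let $G$ be a bounded measurable function on $(a,b)$, with values in the Hermitian $n\times n$ matrices, such that $G\ge\varepsilon>0$. Let $F$ be a subspace of $H^1_0((a,b),\C^n)$ such that
\begin{equation}\label{eq:F}
 \int_a^b\langle v',G^{-1}v'\rangle<\pi^2\int_a^b\langle v,Gv\rangle\qquad\text{for all }v\in F\setminus\{0\}.
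\end{equation}
Then $\dim F\le\int_a^b\Tr G$.
\end{lemma}

\begin{proof}
We equip $L^2((a,b),\C^n)$ with the norm $\|v\|_G^2:=\int\langle v,Gv\rangle$. For $\theta\in[0,2\pi)$, let
\[
 P_\theta v:=-\ri G^{-1}v',\qquad\text{with domain}\quad\big\{v\in H^1((a,b),\C^n):\ v(b)=\re^{\ri\theta}v(a)\big\}.
\]
The operator $-\ri\frac{\mathrm d}{\mathrm dx}$ is self-adjoint on this domain for the usual scalar product, and $G^{\pm1}$ are bounded. Hence $P_\theta$ is self-adjoint for the new scalar product, and it has a compact resolvent. Let $n(\theta)$ be its number of eigenvalues in $(-\pi,\pi)$, counted with multiplicity. The space $F$ lies in the domain of $P_\theta$, and~\eqref{eq:F} reads $\|P_\theta v\|_G<\pi\|v\|_G$. So no non-zero element of $F$ is orthogonal to all these $n(\theta)$ eigenvectors, and
\begin{equation}\label{eq:dimF}
 \dim F\le n(\theta)\qquad\text{for all }\theta .
\end{equation}

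Let us compute the average of $n(\theta)$. We denote by $U_k(x)$ the matrix solution to
\[
 \partial_xU_k=\ri k\,G\,U_k,\qquad U_k(a)=1 .
\]
It is entire in $k$, and unitary for real $k$. The multiplicity of $k$ as an eigenvalue of $P_\theta$ equals that of $\re^{\ri\theta}$ as an eigenvalue of $U_k(b)$. For real $k$, we have $\partial_x(U_k^*\partial_kU_k)=\ri U_k^*GU_k$, hence
\[
 U_k(b)^*\,\partial_kU_k(b)=\ri Q_k,\qquad\text{with}\quad Q_k:=\int_a^bU_k^*GU_k\rd x .
\]
The matrix $Q_k$ is positive definite and $\Tr Q_k=\int_a^b\Tr G$. By Rellich's theorem~\cite[Theorem~II.1.10 and Section~II.6.2]{Kato}, the eigenvalues $\re^{\ri\theta_j(k)}$ of $U_k(b)$, and an orthonormal basis of eigenvectors $w_j(k)$, can be chosen real-analytic in $k\in\R$. Differentiating the eigenvalue equation gives
\[
 \theta_j'(k)=\langle w_j,Q_kw_j\rangle>0,\qquad\text{hence}\qquad\sum_{j=1}^n\theta_j'(k)=\int_a^b\Tr G .
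\]
Now, $n(\theta)$ is the number of pairs $(j,k)$ with $|k|<\pi$ and $\theta_j(k)\in\theta+2\pi\Z$. Since each $\theta_j$ is increasing,
\[
 \frac1{2\pi}\int_0^{2\pi}n(\theta)\rd\theta=\frac1{2\pi}\sum_{j=1}^n\big(\theta_j(\pi)-\theta_j(-\pi)\big)=\int_a^b\Tr G .
\]
We conclude by averaging~\eqref{eq:dimF} over $\theta$.
\end{proof}

\subsection{Reduced states: Proof of Theorem~\ref{th:reduction}}\label{ssec:reduction}

Let $N:=\ND(1)$ and choose $a<b$ with $\Omega\subset(a,b)\times\R^{d-1}$. The form $\int(|\nabla u|^2-|u|^2)$ is negative definite on the span of the first $N$ eigenfunctions. By density, it is also negative definite on some $N$-dimensional space $E\subset C_c^\infty(\Omega)$. Applying~\eqref{eq:slice} to $u(x,\cdot)$ and integrating in $x$, we obtain
\begin{equation}\label{eq:E}
 \int_\Omega|\partial_xu|^2<\int_\Omega\big(|u|^2-|\nabla_yu|^2\big)\le\pi^2\int_\Omega|g(D)u|^2\qquad\text{for all }u\in E\setminus\{0\}.
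\end{equation}

\subsubsection{The reduced operator}
For $y\in\R^{d-1}$, let $e_y\in\cK:=L^2(\R^{d-1})$ be the function
\[
 e_y(p):=(2\pi)^{-(d-1)/2}\sqrt{g(p)}\,\re^{-\ri p\cdot y}.
\]
The map $y\mapsto e_y$ is continuous, $\|e_y\|^2=\rho_g$, and $\langle e_y,e_z\rangle$ is the integral kernel of $g(D)$. We define
\begin{equation}\label{eq:G}
 \boxed{\ G(x):=\int_{\Omega_x}|e_y\rangle\langle e_y|\rd y\ }
 \qquad\text{and}\qquad
 v(x):=\int_{\Omega_x}u(x,y)\,e_y\rd y\quad\text{for }u\in E .
\end{equation}
The operator $G(x)$ is non-negative, measurable in $x$, and satisfies $\Tr G(x)=\rho_g|\Omega_x|$. In particular, it is uniformly bounded. The function $v$ belongs to $C^1_c((a,b),\cK)$. Since $\langle e_y,v(x)\rangle=(g(D)u)(x,y)$, we have
\begin{equation}\label{eq:potential}
 \int_a^b\langle v,Gv\rangle\rd x=\int_\Omega|g(D)u|^2 .
\end{equation}
In addition, $\partial_xu$ vanishes outside $\Omega$, so that $v'(x)=\int_{\Omega_x}\partial_xu(x,y)\,e_y\rd y$. The Cauchy--Schwarz inequality gives
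\begin{equation}\label{eq:CS}
 |\langle w,v'(x)\rangle|^2\le\langle w,G(x)w\rangle\int_{\Omega_x}|\partial_xu|^2\rd y\qquad\text{for all }w\in\cK .
\end{equation}

\subsubsection{Approximation by matrices}
Let $\Pi_n$ be orthogonal projections of rank $n$ on $\cK$, converging strongly to the identity. For $\varepsilon>0$, we set
\[
 v_n:=\Pi_nv\qquad\text{and}\qquad G_n:=\Pi_nG\Pi_n+\varepsilon\quad\text{on }\operatorname{Ran}\Pi_n .
\]
We take $w=G_n^{-1}v_n'$ in~\eqref{eq:CS}. Then $\langle w,v'\rangle=\langle v_n',G_n^{-1}v_n'\rangle$, and $\langle w,Gw\rangle\le\langle w,G_nw\rangle=\langle v_n',G_n^{-1}v_n'\rangle$. It follows that
\begin{equation}\label{eq:kinetic}
 \int_a^b\langle v_n',G_n^{-1}v_n'\rangle\rd x\le\int_\Omega|\partial_xu|^2 .
\end{equation}
By dominated convergence, $\int\langle v_n,Gv_n\rangle$ tends to $\int\langle v,Gv\rangle$ for each $u\in E$. These are quadratic forms on a finite-dimensional space, so the convergence is uniform on the unit sphere of $E$. By~\eqref{eq:E} and~\eqref{eq:potential}, we can therefore fix $n$, independent of $\varepsilon$, such that
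\[
 \int_\Omega|\partial_xu|^2<\pi^2\int_a^b\langle v_n,Gv_n\rangle\le\pi^2\int_a^b\langle v_n,G_nv_n\rangle\qquad\text{for all }u\in E\setminus\{0\}.
\]
In particular, the linear map $u\mapsto v_n$ is injective on $E$. By~\eqref{eq:kinetic}, its range satisfies~\eqref{eq:F} for $G_n$. Lemma~\ref{lem:count} gives
\[
 N\le\int_a^b\Tr G_n\le\rho_g|\Omega|+\varepsilon n(b-a).
\]
Letting $\varepsilon\to0$ proves Theorem~\ref{th:reduction}.

\subsection{The Fermi sea on an interval: Proof of Proposition~\ref{prop:interval} and Theorem~\ref{th:convex}}\label{ssec:interval}

Write $I=(\alpha,\beta)$ and $\widehat\phi(p):=\int\re^{-\ri py}\phi(y)\rd y$. The principal branch $m(p):=\sqrt{1-p^2}$ is holomorphic in the upper and lower half-planes and satisfies $|m(p)|\le1+|p|$. From each side, it extends continuously to the real axis, with
\[
 m(p+\ri0)=\nu(p)-\ri\tau(p)\qquad\text{and}\qquad m(p-\ri0)=\nu(p)+\ri\tau(p).
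\]
Let $y\ge\beta$. The function $\re^{\ri py}\widehat\phi(p)=\int\re^{\ri p(y-z)}\phi(z)\rd z$ is entire. Since $y-z\ge0$ on the support of $\phi$, integrations by parts show that it is $O(|p|^{-3})$ in the closed upper half-plane. Closing the contour there, we get
\[
 \big(\nu(D)\phi-\ri\tau(D)\phi\big)(y)=\frac1{2\pi}\int_\R m(p+\ri0)\,\widehat\phi(p)\,\re^{\ri py}\rd p=0 .
\]
For $y\le\alpha$, the same argument in the lower half-plane gives $(\nu(D)\phi+\ri\tau(D)\phi)(y)=0$. In both cases,
\begin{equation}\label{eq:KK}
 |\nu(D)\phi(y)|=|\tau(D)\phi(y)|\qquad\text{for all }y\notin I .
\end{equation}
On the other hand, $\nu^2-\tau^2=1-p^2$, so Plancherel's theorem gives
\begin{equation}\label{eq:planch}
 \int_\R\big(|\phi|^2-|\phi'|^2\big)=\int_\R|\nu(D)\phi|^2-\int_\R|\tau(D)\phi|^2 .
\end{equation}
By~\eqref{eq:KK}, the contributions of $\R\setminus I$ cancel. This proves Proposition~\ref{prop:interval}.

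\medskip

We can now prove Theorem~\ref{th:convex}. Assume first that $\Omega$ is bounded. Its slices are intervals, so~\eqref{eq:slice} holds with $g=\nu/\pi$. For this choice,
\[ \rho_g=\frac1{2\pi^2}\int_{-1}^1\sqrt{1-p^2}\rd p=\frac1{4\pi},
\]
and Theorem~\ref{th:reduction} gives $\ND(1)\le|\Omega|/(4\pi)$. Applying this to $\sqrt\Lambda\,\Omega$ gives $\ND(\Lambda)\le|\Omega|\Lambda/(4\pi)$. The bound on $\lambda_k$ follows by letting $\Lambda\downarrow\lambda_k$.

If $\Omega$ is unbounded, the sets $\Omega\cap(-R,R)^2$ are convex in the same direction. By the min-max principle and the density of $C_c^\infty(\Omega)$ in $H^1_0(\Omega)$, their eigenvalues converge to those of $\Omega$ as $R\to\infty$. This ends the proof.

\subsection{Arbitrary slices: Proof of Theorem~\ref{th:general}}\label{ssec:general}

As before, we may assume that $\Omega$ is bounded and that $\Lambda=1$. We replace the half-sphere $\sqrt{1-|p|^2}$ by a tangent paraboloid. For $c>0$, let
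\[
 g(p):=\frac{(1+c^2-|p|^2)_+}{2\pi c},\qquad\text{so that}\qquad2\pi c\,g(p)-c^2\ge1-|p|^2 .
\]
Let $I\subset\R^{d-1}$ be any open set and let $\phi\in C_c^\infty(I)$. We expand $\int_I|\pi g(D)\phi-c\phi|^2\ge0$. Since $\phi$ vanishes outside $I$, the terms which contain $\phi$ as a factor can be integrated over the whole space, and we find
\[
 \pi^2\int_I|g(D)\phi|^2\ge\big\langle\phi,(2\pi c\,g(D)-c^2)\phi\big\rangle\ge\int_I\big(|\phi|^2-|\nabla\phi|^2\big).
\]
So~\eqref{eq:slice} holds on all slices, with
\[
 \rho_g=\frac{(1+c^2)^{(d+1)/2}}{2\pi c}\,L_{1,d-1}.
\]
The best choice is $c^2=1/d$, for which $\rho_g=C_dL_{0,d}$ by~\eqref{eq:cd}. Theorem~\ref{th:reduction} gives the result. Finally, the inequality $\Gamma(t+\frac12)<t^{-1/2}\Gamma(t+1)$ at $t=(d+1)/2$ shows that $C_d<\sqrt{2/\pi}\,(1+1/d)^{d/2}<\sqrt{2\re/\pi}$.

\subsection{Products: Proof of Corollary~\ref{cor:products}}\label{ssec:products}

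Let $\lambda_j'$ be the Dirichlet eigenvalues of $\Omega'$. Berezin's inequality~\cite{Berezin} states that $\sum_j(\Lambda-\lambda_j')_+\le L_{1,d'}|\Omega'|\Lambda^{1+d'/2}$. By Theorem~\ref{th:convex} and~\eqref{eq:product}, the number of pairs $(k,j)$ with $\lambda_k+\lambda_j'<\Lambda$ is therefore at most
\[
 L_{0,2}|\Omega|\sum_j(\Lambda-\lambda_j')_+\le L_{0,2+d'}\,|\Omega|\,|\Omega'|\,\Lambda^{1+d'/2}.
\]

\section{Neumann eigenvalues}\label{sec:N}

We now need trial states, which we build by filling the transverse Fermi ball. This leads again to a one-dimensional problem with matrix coefficients.

\subsection{Two bounds for the reduced problem}

The first bound is the Neumann counterpart of Lemma~\ref{lem:count}.

\begin{lemma}\label{lem:Ncount}
Let $K$ be a continuous function on $[a,b]$, with values in the Hermitian $n\times n$ matrices, such that $K\ge-1$. Then $-\partial_x^2+K$, with Neumann conditions on $(a,b)$, has at least $-\frac1\pi\int_a^b\Tr K$ negative eigenvalues.
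\end{lemma}

\begin{proof}
For $\lambda\in\R$, let $X(x,\lambda)$ be the matrix solution to $X''=(K-\lambda)X$ with $X(a)=1$ and $X'(a)=0$. The matrix $X^*X'$ is Hermitian. Hence $Z_\pm:=X\pm\ri X'$ satisfy
\[
 Z_\pm^*Z_\pm=S:=X^*X+X'^*X'>0,
\]
and $U:=Z_-Z_+^{-1}$ is unitary. The multiplicity of $\lambda$ as a Neumann eigenvalue is $\dim\ker X'(b,\lambda)=\dim\ker(U(b,\lambda)-1)$.

Let $\vartheta(x,\lambda)$ be the continuous argument of $\det U$ with $\vartheta(a,\lambda)=0$. Using $Z_\pm^{-1}=S^{-1}Z_\pm^*$, we find
\[
 \partial_x\vartheta=-\ri\Tr\big[S^{-1}(Z_-^*Z_-'-Z_+^*Z_+')\big]=2\Tr\big[S^{-1}\big(X'^*X'-X^*(K-\lambda)X\big)\big].
\]
Adding the two identities $Z_\pm S^{-1}Z_\pm^*=1$ gives $XS^{-1}X^*+X'S^{-1}X'^*=1$. Since $X'^*X'\ge-X'^*KX'$, we deduce that $\partial_x\vartheta(x,0)\ge-2\Tr K(x)$, hence
\begin{equation}\label{eq:phase}
 \vartheta(b,0)\ge-2\int_a^b\Tr K .
\end{equation}

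At $\lambda=-2$, we have $X^*X'=\int_a^x(X'^*X'+X^*(K+2)X)>0$ for $x>a$. For $\eta\neq0$, this gives
\[
 \operatorname{Im}\langle Z_+\eta,UZ_+\eta\rangle=-2\langle\eta,X^*X'\eta\rangle<0 .
\]
So the eigenvalues of $U(x,-2)$ stay in the open lower half-plane for $x>a$. By continuity in $x$, $\vartheta(b,-2)$ is the sum of the arguments $\theta_j(-2)\in(-\pi,0)$ of the eigenvalues of $U(b,-2)$. We extend them to continuous arguments $\theta_j(\lambda)$ of the eigenvalues of $U(b,\lambda)$ for $\lambda\in[-2,0]$, and their sum remains $\vartheta(b,\lambda)$. On $(-2,0)$, the function $\theta_j$ takes every value of $2\pi\Z\cap[0,\theta_j(0))$, and there are at least $\theta_j(0)/(2\pi)$ such values. The number of negative eigenvalues is thus at least $\vartheta(b,0)/(2\pi)$, and we conclude with~\eqref{eq:phase}.
\end{proof}

The second bound is known. It follows from the first of the matrix Buslaev--Faddeev--Zakharov trace formulas of Laptev and Weidl~\cite[Section~1]{LW}, in which the continuous spectrum contributes with a sign. The scalar case is due to Glaser, Grosse and Martin~\cite{GGM} and to Schmincke~\cite{Schmincke}.

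\begin{lemma}[\cite{LW}]\label{lem:LW}
Let $K$ be a smooth compactly supported function on $\R$, with values in the Hermitian $n\times n$ matrices. Let $-\kappa_j^2$, with $\kappa_j>0$, be the negative eigenvalues of $-\partial_x^2+K$ on $L^2(\R,\C^n)$, counted with multiplicity. Then $\sum_j\kappa_j\ge-\frac14\int_\R\Tr K$.
\end{lemma}

\subsection{Reduction of the Neumann problem: Proof of Theorem~\ref{th:neumann}}\label{ssec:Nproof}

By scaling, we take $\Lambda=1$. Let $\delta>0$. Since $|\partial\Omega|=0$, there are $\chi_\pm\in C_c^\infty(\R^d)$ with $0\le\chi_-\le\one_\Omega\le\chi_+$ and $\int(\chi_+-\chi_-)\le\delta$. We choose a box $(a,b)\times Q$ containing their supports, where $Q=(-\frac L2,\frac L2)^{d-1}$, and we set
\[
 \mathcal B_L:=\Big\{p\in\tfrac{2\pi}L\Z^{d-1}:\ |p|<1\Big\},\qquad
 \cK_L:=\operatorname{span}\big\{\re^{\ri p\cdot y}:\ p\in\mathcal B_L\big\}\subset L^2(Q).
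\]
We define the Hermitian operator $K(x)$ on $\cK_L$ by
\[
 \langle f,K(x)f\rangle:=\int_Q\big(\chi_+(x,y)|\nabla f(y)|^2-\chi_-(x,y)|f(y)|^2\big)\rd y .
\]
It is smooth in $x$, supported in $(a,b)$, and satisfies $K\ge-1$. Computing the trace in the basis of plane waves, we get
\begin{equation}\label{eq:traceK}
 -\int\Tr K=\frac1{L^{d-1}}\sum_{p\in\mathcal B_L}\Big(\int\chi_--|p|^2\int\chi_+\Big)\longrightarrow L_{1,d-1}|\Omega|
\end{equation}
when $L\to\infty$ and then $\delta\to0$.

For $v\in H^1((a,b),\cK_L)$, the function $u(x,y):=v(x)(y)$ belongs to $H^1(\Omega)$. Since $\Omega\subset(a,b)\times Q$, we have, for all $\kappa\ge0$,
\begin{equation}\label{eq:trial}
 \int_\Omega\big(|\nabla u|^2-(1-\kappa^2)|u|^2\big)\le\int_a^b\big(\|v'\|^2+\langle v,Kv\rangle+\kappa^2\|v\|^2\big)\rd x .
\end{equation}
On any space where the right-hand side is negative definite, the map $v\mapsto u|_\Omega$ is therefore injective. By the min-max principle, the dimension of such a space is at most $\NN(1-\kappa^2)$.

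We first take $\kappa=0$. Lemma~\ref{lem:Ncount} gives $\NN(1)\ge-\frac1\pi\int\Tr K$, and~\eqref{eq:Ncount} follows from~\eqref{eq:traceK} and~\eqref{eq:cd}.

Next, we use the eigenfunctions of $-\partial_x^2+K$ on the whole line. Restricting the integral from $\R$ to $(a,b)$ only lowers the right-hand side of~\eqref{eq:trial}, because $K$ vanishes outside $(a,b)$. Hence $\NN(1-\kappa^2)\ge\#\{j:\ \kappa_j>\kappa\}$. Integrating in $\kappa$ and using Lemma~\ref{lem:LW}, we obtain
\[
 \sum_k(1-\mu_k)_+^{1/2}=\int_0^\infty\NN(1-\kappa^2)\rd\kappa\ge\sum_j\kappa_j\ge-\frac14\int\Tr K .
\]
Since $\frac14L_{1,d-1}=L_{1/2,d}$ by~\eqref{eq:product}, the limit~\eqref{eq:traceK} gives~\eqref{eq:Nriesz}.

\subsection{Cylinders: Proof of Corollary~\ref{cor:cylinder}}

The Neumann eigenvalues of $\Omega\times(0,\ell)$ are the numbers $\mu_k+\pi^2j^2/\ell^2$ with $k\ge1$ and $j\ge0$. For $t>0$, there are at least $\ell t/\pi$ integers $j\ge0$ with $\pi j/\ell<t$. By~\eqref{eq:Nriesz} and~\eqref{eq:product}, the number of eigenvalues below $\Lambda$ is thus at least
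\[
 \frac\ell\pi\sum_k(\Lambda-\mu_k)_+^{1/2}\ge L_{0,d+1}\,\ell\,|\Omega|\,\Lambda^{(d+1)/2}=W_{\Omega\times(0,\ell)}(\Lambda).
\]

\appendix
\section{Slices with two components}\label{sec:app}

We show that~\eqref{eq:slice}, with the sharp choice $g=\nu/\pi$, can fail on a union of two intervals. The general planar case of the conjecture therefore requires an additional idea.

The functions $1$, $p$ and $\nu(p)$ are linearly independent on $(-1,1)$. So there is a Schwartz function $f$, with $\widehat f\in C_c^\infty(-1,1)$, such that $f(0)=f'(0)=0$ and $\nu(D)f(0)=1$. For small $\ell>0$, we cut $f$ off smoothly on the scale $\ell$ near the origin, and also at a large distance $R=R(\ell)$. Since $f(y)=O(y^2)$, this gives a function $\phi\in C_c^\infty(I)$, where $I=\{\ell<|y|<R\}$, with $\|\phi-f\|_{H^1}^2=O(\ell^3)$.

As $\tau(D)f=0$ and $|\tau(p)|\le|p|$, we have $\int_\R|\tau(D)\phi|^2=O(\ell^3)$. On the other hand, $\nu(D)\phi\to\nu(D)f$ uniformly, so that $\int_{-\ell}^\ell|\nu(D)\phi|^2\sim2\ell$. For $\ell$ small enough, \eqref{eq:planch} then gives
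\[
 \int_I\big(|\phi|^2-|\phi'|^2\big)>\int_I|\nu(D)\phi|^2 .
\]

\end{document}
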